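\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{theore}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{rrema}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\com{\mathbb{C}}
\newcommand\af{\mathbb{A}}
\newcommand\p{\mathbb{P}}
\newcommand\oo{\mathcal{O}}
\newcommand\xx{\mathcal{X}}
\newcommand\yy{\mathcal{Y}}
\newcommand\vv{\mathcal{V}}
\newcommand\dmo{DM^{o}_{gm}}
\DeclareMathOperator\vol{Vol}
\DeclareMathOperator\burn{Burn}
\DeclareMathOperator\fr{Frac}

\begin{document}

\title{Birational motives of degenerating cubic hypersurfaces; applications to the specialization method}
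\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the limit of the birational motive, and of the birational type, of a smooth cubic hypersurface of dimension $n\ge 2$ along an arbitrary one-parameter degeneration in characteristic zero. There are only two outcomes. Either the cubic has potentially good reduction, or the limit motive is $\z$ and the Kontsevich--Tschinkel volume is $[\p^n]$. It follows that being birational to a cubic hypersurface is preserved by specialization in smooth proper families, and that a very general quartic double solid is not stably birational to a cubic hypersurface of any dimension.

We also treat all characteristics and valuations of all ranks. A smooth cubic with bad reduction over an algebraically closed valued field has a single $R$-equivalence class over every henselian extension of that field.

Cubics are the only hypersurfaces for which the stable rationality of the very general member is still open. We do not settle this question. Our results show that the invariants used for all higher degrees are trivial on every degeneration of cubics with bad reduction, whatever model is chosen.
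\end{abstract}

\tableofcontents

\section*{Introduction}

Let $(C,0)$ be a smooth pointed curve over an algebraically closed field $k$ of characteristic zero, and let $X$ be a smooth projective variety of dimension $n$ over $k(C)$. Choose a regular model of $X$ whose special fibre is supported on a strict normal crossing divisor $E=\bigcup E_i$. Two objects measure what remains of the birational geometry of $X$ at $0$. One is the motive $M^o(E)$ in the triangulated category $\dmo$ of birational motives of Kahn and Sujatha \cite{ks}. The other is the {\it volume}
$$\vol(X)=\sum_{I\neq\emptyset}(-1)^{|I|-1}[E_I\times \p^{|I|-1}],\qquad E_I=\bigcap_{i\in I}E_i,$$
a formal combination of birational types \cite{kt,ns}.

Bondarko and Sosnilo \cite{bs} study the weight structure on $\dmo$ whose heart is generated by smooth varieties, and they single out non-smooth schemes as a source of objects outside the heart. The $M^o(E)$ are objects of this sort. They matter for the rationality problem, since the {\it specialization method} proves irrationality by showing that a special fibre is non-trivial in this or a closely related sense.

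This method has now settled all hypersurfaces of degree at least $4$. The very general one is not stably rational in any positive dimension, by the work of Hotchkiss \cite{hot} and of B\"ohning, von Bothmer, Pirutka and Zhang \cite{bbpz}. For cubics the only known case is dimension $3$, due to Engel, de Gaay Fortman and Schreieder \cite{efs}, whose argument is of a different kind. So one is led to the following questions.

(i) What are $M^o(E)$ and $\vol(X)$ when $X$ is a cubic hypersurface?

(ii) Can a well-chosen degeneration of cubics of dimension $n\ge 4$ give an obstruction, for instance by having a very general cubic threefold among its strata?

(iii) Do degenerations to positive characteristic give more?

Our answer to (i) is complete, and it gives a negative answer to (ii).

\begin{theore}\label{tmain}
Let $X$ be a smooth cubic hypersurface of dimension $n\ge 2$ over $k(C)$. After a suitable finite base change, one of the following statements holds for all snc models of $X$, and it continues to hold after every further finite base change.

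1. $X$ extends to a smooth family of cubics with special fibre $Y$, and we have $M^o(E)\cong M^o(Y)$ and $\vol(X)=[Y]$.

2. $M^o(E)\cong\z$ and $\vol(X)=[\p^n]$.
\end{theore}

Individual strata $E_I$ can certainly be irrational; elliptic curves, K3 surfaces and cubics of lower dimension all occur. The theorem says that in case 2 they always cancel. They do so in the strong sense that the complex formed by their birational motives is homotopy equivalent to $\z$ (Corollary \ref{cwc}).

The theorem also has positive consequences. Kontsevich and Tschinkel proved that rationality specializes in smooth proper families. We deduce that the property of being birational to a cubic hypersurface specializes too (Corollary \ref{cspec}). We also obtain an obstruction to being stably birational to a cubic of {\it any} dimension (Corollary \ref{cam}).

Question (iii) is answered by a second theorem, whose proof is elementary.

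\begin{theore}\label{thens}
Let $K$ be an algebraically closed valued field of any characteristic, residue characteristic and rank. Let $X$ be a smooth cubic hypersurface of dimension $n\ge 2$ over $K$ that does not reduce to a smooth cubic in any system of coordinates. Then for every henselian valued extension $L$ of $K$, all points of $X(L)$ are $R$-equivalent and $A_0(X_L)=0$.
\end{theore}

Hence, for such an $X$, the special fibre of every proper model of every variety birational to $X$ satisfies the conclusion that one tries to contradict in the specialization method (Corollary \ref{cdiag}). Combining the theorem with \cite{efs}, we obtain a non-zero zero-cycle that dies over the henselizations at all extensions of a given valuation (Corollary \ref{clg}).

We stress that the stable rationality of very general cubics of dimension $n\ge4$ is not decided here. What we prove is that these specialization invariants cannot decide it.

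Both theorems come from one fact about cubics that are semistable in the sense of geometric invariant theory. At every singular point, {\it closed or not}, the quadratic part of the equation contains a hyperbolic plane over the residue field. The non-closed points are the essential ones, since a singular locus with an anisotropic transversal quadric can contribute to the limit.

The paper is organized as follows. Notation is fixed in \S\ref{snot}. In \S\ref{sgit} we prove the statement on semistable cubics. In \S\ref{ssplit} we show that singularities of this type affect neither birational motives nor volumes. Theorem \ref{tmain} and its consequences are proved in \S\ref{szero}, and Theorem \ref{thens} in \S\ref{shens}. The latter section does not depend on \S\S\ref{ssplit}--\ref{szero}.

\begin{rrema}\label{rintro}
We describe the relation of this paper to earlier work.

1. The specialization method is due to Voisin \cite{voi}. It was developed in \cite{ctp,tot,sch,ps,ls} in terms of cycles, and in \cite{ns,kt,no} in terms of volumes. It is classical that a singular integral cubic that is not a cone is rational, and it is known that the existing constructions do not apply to cubics; see the survey \cite{schs}. That observation concerns only the obvious special fibre. It says nothing about the divisors over the singular locus, or about unions of rational varieties with irrational intersections, which are what \cite{no,ps,ls} exploit. Our theorems cover all models.

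2. Ordinary double points do not contribute to the volume by \cite{ns,kt}. Proposition \ref{psplit} extends this to a class of non-isolated singularities and to birational motives.

3. The parametrization of a cubic by tangent lines along a rational curve, used in \S\ref{shens}, is classical; see \cite{man,kuni}. Semistable models were introduced into the arithmetic of hypersurfaces by Koll\'ar \cite{kpol} and were applied to cubics by Tian \cite{tian}. For $R$-equivalence on cubics over $p$-adic fields see Madore \cite{mad}.

4. Stable irrationality can be transferred from cubics to other varieties by degeneration; see \cite{fl}. Stably rational smooth cubics exist in all dimensions $n\geq 3$ by \cite{tz}.
\end{rrema}

\section{Some notation and conventions}\label{snot}

Throughout, $k$ is an algebraically closed field. It has characteristic zero in \S\S\ref{ssplit}--\ref{szero} and arbitrary characteristic elsewhere. Varieties are reduced, separated and of finite type; \'etale morphisms are separated and of finite type. A {\it Nisnevich neighbourhood} of a point $y$ is an \'etale morphism together with a point over $y$ that has the same residue field.

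Let $f$ be a cubic form on a vector space $W$ of dimension $n+2$. We write $d_xf$ for its differential at $x$, and $q_y(x)=d_xf(y)$ for the polar quadric of $y$. There is a symmetric trilinear form $T$ such that, in every characteristic,
\begin{equation}\label{epol}
\begin{aligned}
f(x+y)&=f(x)+q_y(x)+q_x(y)+f(y),\\
q_y(x+z)&=q_y(x)+T(y,x,z)+q_y(z).
\end{aligned}
\end{equation}
In particular $T(y,x,x)=2q_y(x)$. A vector $y$ is {\it singular} if $f(y)=0$ and $d_yf=0$. In this case $f(y+w)=q_y(w)+f(w)$, so $q_y$ is the quadratic part of the equation at $y$. We often identify a non-zero vector with its class in $\p(W)$.

Semistability refers to the action of $SL(W)$. We use only the following consequence of it.

\smallskip
$(*)$ {\it If the coordinates on $W$ can be given integer weights with negative sum so that all monomials of $f$ have non-negative weight, then $f$ is not semistable.}
\smallskip

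Indeed, after subtracting the average weight we get weights with sum zero for which all monomials have positive weight.

A {\it family} is a flat morphism $\vv\to C$ to a smooth pointed curve $(C,0)$, and $V_0$ is its fibre over $0$. We shrink $C$ around $0$ whenever convenient. A {\it finite base change} is a finite morphism of smooth pointed curves. An {\it snc model} of a smooth projective $X/k(C)$ is a smooth variety, projective over $C$, with generic fibre $X$, whose reduced special fibre $E$ is a strict normal crossing divisor.

For a proper variety $X$ over a field $L$, two points of $X(L)$ are {\it $R$-equivalent} if they are joined by a chain of $L$-morphisms $\p^1\to X$. We write $A_0(X)$ for the group of zero-cycles of degree zero modulo rational equivalence.

\section{On the singularities of semistable cubics}\label{sgit}

\subsection{Polar quadrics at singular points}

\begin{pr}\label{pkey}
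Let $n\ge 2$, let $f$ be a semistable cubic form over $k$, let $Y=\{f=0\}\subset\p^{n+1}$, and let $\Sigma$ be the singular locus of $Y$. Let $l$ be any field containing $k$ and let $y\in\Sigma(l)$. Then the following statements hold.

1. There is a point $v\in Y(k)$ with
$$q_y(v)=0,\qquad T(y,v,-)\neq 0,$$
such that either {\rm (a)} $v$ is singular, or {\rm (b)} the linear forms $d_vf$ and $T(y,v,-)$ are linearly independent over $l$.

2. There is a two-dimensional subspace $\Pi\subset W$, defined over $k$, on which $q_y$ is a hyperbolic plane over $l$.

3. $Y$ is integral and $\dim\Sigma\le n-2$. If $\Sigma\ne\emptyset$, then $Y$ is rational.
\end{pr}
\begin{proof}
1. Every singular $v$ satisfies $q_y(v)=d_vf(y)=0$. So we are in case (a) unless
\begin{equation}\label{ecase}
T(y,v,-)=0\quad\text{for all singular } v\in W.
\end{equation}
Assume (\ref{ecase}) from now on.

Let $\Lambda\subset W$ be the smallest $k$-subspace with $y\in\Lambda\otimes l$, and put $a=\dim\Lambda\ge1$. For $v\in W$ we have $q_y(v)=0$ if and only if $q_\lambda(v)=0$ for all $\lambda\in\Lambda$. Likewise $T(y,v,-)=0$ if and only if $T(\Lambda,v,-)=0$.

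The $k$-points of the Zariski closure of the vector $y$ are singular and span $\Lambda$. Hence (\ref{ecase}) gives $T(\Lambda,\Lambda,-)=0$. By (\ref{epol}), a sum of singular vectors of $\Lambda$ is then singular, so all of $\Lambda$ is singular. Choosing a complement $W'$ of $\Lambda$, we obtain
$$f(x+z)=q_x(z)+f(z)\qquad (x\in\Lambda,\ z\in W').$$
Consider the two subsets
\begin{align*}
S&=\{z\in W':\ q_\lambda(z)=0\ \forall\lambda\in\Lambda,\ \ f(z)=0\},\\
V&=\{z\in W':\ q_\lambda(z)=0\ \forall\lambda\in\Lambda,\ \ T(\Lambda,z,-)=0\}.
\end{align*}
The set $S$ is a cone defined by $a+1$ equations, and $V$ is a linear subspace. We claim that $S\not\subset V$.

Suppose that $S\subset V$. Write $W'=V\oplus W''$ and put $b=\dim W''$. Comparing dimensions gives $b\le a+1$. Also
$$f(x+u+z)=q_x(z)+f(u+z)\qquad(x\in\Lambda,\ u\in V,\ z\in W'').$$

If $b\le a$, give the coordinates on $\Lambda,V,W''$ the weights $-3,0,2$. All monomials have non-negative weight, and the sum of the weights is $2b-3a<0$. This contradicts $(*)$.

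If $b=a+1$, the quadrics $q_\lambda$ have a common zero $z_0\ne0$ in $W''$. The polynomial $u\mapsto f(u+z_0)$ has no zero on $V$, since a zero would give a point of $S\setminus V$. So this polynomial is constant, and its cubic part $f|_V$ vanishes. Now use the weights $-4,-1,2$. All monomials have non-negative weight. As $n+2=2a+1+\dim V$, the sum of the weights is
$$-4a-\dim V+2(a+1)=1-n<0.$$
This again contradicts $(*)$, and the claim is proved.

Choose $v\in S\setminus V$. Then $f(v)=q_y(v)=0$ and $T(y,v,-)\neq0$. For $\lambda\in\Lambda$ we have $f(v+\lambda)=0$ and $T(y,v+\lambda,-)=T(y,v,-)\neq 0$. Hence $v+\lambda$ is not singular, by (\ref{ecase}). This means that
$$d_{v+\lambda}f=d_vf+T(\lambda,v,-)\neq0\quad\text{for all }\lambda\in\Lambda.$$
So $d_vf$ does not lie in the $k$-subspace $T(\Lambda,v,-)$ of $W^*$. The non-zero form $T(y,v,-)$ lies in the $l$-span of this subspace, and (b) follows.

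2. Choose $w\in W$ with $T(y,v,w)\neq0$, and let $\Pi$ be spanned by $v$ and $w$. The form $q_y|_\Pi$ is non-degenerate and isotropic.

3. If $Y$ is not integral, then $f$ has a linear factor $x_0$. Give $x_0$ the weight $2$ and the other coordinates the weight $-1$. The sum is $1-n<0$, contradicting $(*)$. So $Y$ is integral.

By assertion 2, every $z\in\Sigma(k)$ is a point of multiplicity exactly two. Hence $Y$ is not a cone with vertex $z$, and the projection from $z$ is birational.

Finally, suppose that $\Sigma$ has a component $Z$ of dimension $n-1$. If $Z$ is not linear, choose $z\in Z(k)$ that is not a vertex of $Z$. A line through two singular points lies in $Y$. So the join of $z$ and $Z$, which has dimension $n$, equals $Y$. Then $Y$ is a cone with vertex $z$, which is impossible. If $Z=\p(\Lambda)$ is linear, then $f=q_x(z)+f(z)$ as above, with $\dim\Lambda=n$ and $\dim W'=2$. The weights $-3,2$ have sum $4-3n<0$, contradicting $(*)$.
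\end{proof}

\begin{rema}\label{rsharp}
The hypotheses cannot be dropped. For $n=1$ the triangle $x_0x_1x_2=0$ is semistable and reducible. Over $\mathbb{R}$ a semistable cubic can have a node with a definite quadratic part. The corresponding smoothings have disconnected real loci, and so are not stably rational over $\mathbb{R}$. For irrational cubics over other non-closed fields see \cite{ct}.
\end{rema}

\subsection{Semistable models}

We recall the semistable reduction theorem of geometric invariant theory.

\begin{pr}\label{pss}
Let $K$ be an algebraically closed field with valuation ring $\oo$, and let $F$ be a cubic form over $K$ that defines a smooth hypersurface. After a linear change of coordinates and a rescaling, $F$ has coefficients in $\oo$ and its reduction is semistable.
\end{pr}
\begin{proof}
The form $F$ is semistable, since its discriminant is non-zero. For the algebraic closure of a complete discretely valued field the assertion is therefore the usual one. See \cite[Lemma 5.3]{mum}, and \cite{ses,alp} for invariant theory over an arbitrary base.

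The semistable locus is an open subscheme over $\z$ of the space of forms \cite{ses}. So for fixed $n$ the assertion is a first-order statement about valued fields. The theory of algebraically closed non-trivially valued fields with given characteristic and residue characteristic is complete \cite{rob}, and the general case follows. For the trivial valuation there is nothing to prove.
\end{proof}

\section{Birational motives and volumes at split double points}\label{ssplit}

In this section and the next one, $k$ has characteristic zero.

\subsection{A reminder on the two invariants}\label{srem}

Every $k$-variety $V$ has a motive in Voevodsky's category $DM^{eff}_{gm}$ with integral coefficients; see \cite[\S4.1]{voe} and \cite{mvw}. We write $M^o(V)$ for its image in $\dmo$. The latter category is the idempotent completion of the quotient of $DM^{eff}_{gm}$ by the Tate twists \cite{ks}. We use the following standard properties.

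\begin{enumerate}
\item[(M1)] A birational morphism of smooth varieties induces an isomorphism on $M^o$. So does the projection $\p^1\times V\to V$, for every $V$.
\item[(M2)] Elementary Nisnevich squares give Mayer--Vietoris triangles.
\item[(M3)] Let $V'\to V$ be proper and an isomorphism outside a closed subset $Z$ with preimage $Z'$. Then $M^o(V')\to M^o(V)$ and $M^o(Z')\to M^o(Z)$ have isomorphic cones.
\end{enumerate}

We also need the relative form of the volume. Let $\burn_n(Z)$ be the free abelian group on the isomorphism classes of morphisms $\operatorname{Spec}F\to Z$, where $F$ is the function field of an $n$-dimensional $k$-variety. By \cite[Theorem 4]{kt}, to every $(n+1)$-dimensional variety $V$ and every nowhere dense closed subset $Z\subset V$ one can attach an element $\partial_Z(V)\in\burn_n(Z)$ with the following properties.

\begin{enumerate}
\item[(V1)] If $V$ is smooth and $Z=\bigcup E_i$ is a strict normal crossing divisor, then $\partial_Z(V)=\sum_{I\ne\emptyset}(-1)^{|I|-1}[E_I\times\p^{|I|-1}\to Z]$.
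\item[(V2)] If $\pi:V'\to V$ is proper and birational, then $\partial_Z(V)=\pi_*\partial_{\pi^{-1}Z}(V')$.
\end{enumerate}

For a family $\vv\to C$ we take $Z=V_0$. For $y\in V_0$ we write $\partial_y(\vv)$ for the part of $\partial_{V_0}(\vv)$ formed by the fields that map to $y$. It is a combination of extensions of $k(y)$. Pulling back a resolution and applying (V1) and (V2) gives the following.

\begin{enumerate}
\item[(V3)] $\partial_y(\vv)$ is unchanged if $\vv$ is replaced by a Nisnevich neighbourhood of $y$. If $\vv\to C$ is smooth at $y$, then $\partial_y(\vv)$ is $[k(y)]$ when $y$ is a generic point of $V_0$, and is zero otherwise.
\end{enumerate}

For a proper family, the image of $\partial_{V_0}(\vv)$ in $\burn_n(\operatorname{Spec}k)$ is the volume of the generic fibre $X$. By (V2) it depends only on the birational type of $X$ over $k(C)$. By (V1) we have $\vol(X\times\p^m)=\vol(X)\cdot[\p^m]$.

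\subsection{The local model}

\begin{defi}\label{dsplit}
Let $\vv\to C$ be a family of relative dimension $n$. A point $y\in V_0$ is a {\it split double point} if the following holds. Near $y$ the family is given by one equation $h=0$ in an open subset of $\af^2\times\af^{n-1}\times C$. The two partial derivatives of $h$ along $\af^2$ vanish at $y$, and the quadratic part of $h$ along $\af^2$ is a hyperbolic plane over $k(y)$.
\end{defi}

This property is preserved by finite base change.

For a smooth connected variety $S$ and a regular function $g\neq0$ on $S$, put
\begin{align*}
N(S,g)&=\{uv=g\}\subset\af^2\times S,\\
B(S,g)&=\{uv_1=gv_0\}\subset\af^1\times S\times\p^1.
\end{align*}
Then $B(S,g)$ is the blow-up of $\af^1\times S$ along $\{u=g=0\}$, and $N(S,g)$ is its open subset $v_0\neq0$. Along the complement $v_0=0$, the variety $B(S,g)$ is smooth over $S$.

\begin{lem}\label{lloc}
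Let $y$ be a split double point of $\vv\to C$, and assume that $V_0$ is normal at $y$. Then there exist an \'etale morphism $S\to\af^{n-1}\times C$, a point $s\in S_0$ and a function $g$ on $S$, not vanishing identically on $S_0$ near $s$, with the following property. The pointed families $(\vv,y)$ and $(N(S,g),(0,0,s))$ have a common Nisnevich neighbourhood over $C$.
\end{lem}
\begin{proof}
Let $\alpha,\beta$ be the coordinates on $\af^2$. The scheme $\partial_\alpha h=\partial_\beta h=0$ is \'etale over $\af^{n-1}\times C$ near $y$. Let $S$ be a small neighbourhood of $y$ in this scheme, let $s=y$, and let $g=-h|_S$.

The variety $\af^2\times S$ is a Nisnevich neighbourhood of $y$ in the ambient space, through the tautological section of $\af^2\times S\to S$. Translate $\alpha$ and $\beta$ so that they vanish on this section. Then
$$h=-g+h_{20}\alpha^2+h_{11}\alpha\beta+h_{02}\beta^2$$
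with regular functions $h_{ij}$. The discriminant $h_{11}^2-4h_{20}h_{02}$ is a non-zero square at our point. Adjoining its square root gives a Nisnevich neighbourhood on which $h=uv-g$, where $u,v$ are independent combinations of $\alpha,\beta$. The map $(u,v,\mathrm{pr}_S)$ to $\af^2\times S$ is \'etale at our point and sends it to $(0,0,s)$, with the same residue field.

If $g$ vanished on $S_0$ near $s$, then $V_0$ would be singular in codimension one at $y$.
\end{proof}

\subsection{Split double points do not contribute}

\begin{defi}
A variety $V$ is {\it mild} if $M^o(\widetilde V)\to M^o(V)$ is an isomorphism for some resolution of singularities $\widetilde V\to V$.
\end{defi}

By (M1) this does not depend on the resolution.

\begin{lem}\label{lmild}
Assume that every singular point of $V$ has a Nisnevich neighbourhood that is \'etale over some $N(S,g)$. Then $V$ is mild.
\end{lem}
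\begin{proof}
Resolutions pull back along \'etale morphisms. So by (M2), if three corners of an elementary Nisnevich square are mild, then so is the fourth. In particular:

\smallskip
$(**)$ {\it If $V'\to V''$ is \'etale and is an isomorphism over a closed subset containing the singular locus of $V''$, then $V'$ is mild if and only if $V''$ is.}
\smallskip

{\it Step 1. $N=N(S,g)$ is mild.} Put $B=B(S,g)$ and $D=\{g=0\}\subset S$. The morphism $B\to\af^1\times S$ is an isomorphism outside $0\times D$, and the preimage of $0\times D$ is $\p^1\times D$. By (M3) and (M1) it induces an isomorphism on $M^o$. By (M1) so does the composite $\widetilde B\to\af^1\times S$. Hence $B$ is mild, and so is $N$ by $(**)$.

{\it Step 2. Every $N'$ \'etale over $N$ is mild.} The singular locus of $N$ lies in $Z=\{u=v=0\}\cong D$. Let $Z'$ be the preimage of $Z$ in $N'$.

Suppose first that $Z'\cong D\times_SS'$ over $D$ for some \'etale $S'\to S$. Put $N''=N\times_SS'$; it is mild by Step 1. Remove from $N'\times_NN''$ the complement of the diagonal in $Z'\times_ZZ'$. The result is \'etale over both $N'$ and $N''$, and both maps are isomorphisms over $Z'$. So $N'$ is mild by $(**)$.

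The supposition holds Zariski locally on $N'$, because \'etale $D$-schemes locally extend to \'etale $S$-schemes. It is also inherited by open subsets. The general case follows from (M2) by induction on the size of an open cover.

{\it Step 3.} Let $U\subset V$ be the largest open subset such that all \'etale $U$-schemes are mild. It exists by (M2) and contains the smooth locus.

Suppose that $U\ne V$, and let $y$ be a generic point of $V\setminus U$. Take a Nisnevich neighbourhood $V'$ of $y$ as in the hypothesis. After shrinking $V'$, the varieties $U$ and $V'$ form an elementary Nisnevich cover of an open set $U_1\supset U\cup\{y\}$. Pull this cover back to any \'etale $U_1$-scheme. Three corners of the resulting square are mild, by Step 2 and the choice of $U$. So all \'etale $U_1$-schemes are mild, which contradicts the maximality of $U$.
\end{proof}

\begin{pr}\label{psplit}
Let $\vv\to C$ be a projective family with smooth generic fibre $X$. Assume that $V_0$ is integral and normal, and that all its singular points are split double points. Then for every snc model of $X$ we have
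$$M^o(E)\cong M^o(\widetilde{V_0}),\qquad \vol(X)=[V_0].$$
\end{pr}
\begin{proof}
We may assume that $\vv$ is smooth over $C\setminus\{0\}$. By Lemmas \ref{lloc} and \ref{lmild}, both $\vv$ and $V_0$ are mild.

Let $\yy$ be the given snc model. Choose a smooth $\yy'$ with proper morphisms to $\yy$ and to $\vv$ that are isomorphisms over $C\setminus\{0\}$. Both morphisms induce isomorphisms on $M^o$. If $E'$ is the special fibre of $\yy'$, then (M3) gives
$$M^o(E)\cong M^o(E')\cong M^o(V_0)\cong M^o(\widetilde{V_0}).$$

For the volume, by (V3) it suffices to show that $\partial_y(\vv)=0$ for each singular point $y$ of $V_0$. By Lemma \ref{lloc} and (V3) we may replace $(\vv,y)$ by $B=B(S,g)$ with its point $y=(0,0,s)$. Here $k(s)$ has transcendence degree at most $n-2$ over $k$, since $V_0$ is normal.

Apply (V2) to $B\to\af^1\times S$ at the point $(0,s)$, whose fibre is $\p^1_{k(s)}$. The target is smooth over $C$, and $(0,s)$ is not a generic point of its special fibre. Hence
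$$\sum_{x\in\p^1_{k(s)}}\partial_x(B)=0$$
as a combination of extensions of $k(s)$.

The family $B\to C$ is smooth at every $x\neq y$ of this line. Such an $x$ is not a generic point of $B_0$, because $k(x)$ has transcendence degree at most $n-1$. So $\partial_x(B)=0$ by (V3). Since $k(y)=k(s)$, we conclude that $\partial_y(B)=0$.
\end{proof}

\section{On degenerations of cubics in characteristic zero}\label{szero}

\subsection{The limit motive and its weight complex}

\begin{proof}[Proof of Theorem \ref{tmain}]
Extend the valuation at $0$ to an algebraic closure of $k(C)$ and apply Proposition \ref{pss}. After a finite base change, $X$ extends to a family of cubics $\xx\subset\p^{n+1}\times C$ whose special fibre $Y=\{f=0\}$ is semistable. This remains true after any further base change. By Proposition \ref{pkey}(3), $Y$ is integral and regular in codimension one. Being a hypersurface, it is normal.

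Let $y$ be a singular point of $Y$, and let $\Pi$ be given by Proposition \ref{pkey}(2) with $l=k(y)$. We have $T(y,y,-)=2d_yf=0$, whereas $q_y$ is non-degenerate on $\Pi$. So $y\notin\Pi\otimes l$, and there is a linear form $x_0$ over $k$ that vanishes on $\Pi$ but not at $y$. The affine chart $x_0=1$ is a product $\Pi\times\af^{n-1}$, and the quadratic part of the equation along $\Pi$ at $y$ is $q_y|_\Pi$. Thus $y$ is a split double point.

Proposition \ref{psplit} now gives $M^o(E)\cong M^o(\widetilde Y)$ and $\vol(X)=[Y]$. If $Y$ is smooth, this is statement 1. Otherwise $Y$ is rational by Proposition \ref{pkey}(3), and we obtain statement 2.
\end{proof}

Put $E^{(j)}=\coprod_{|I|=j}E_I$. By (M3), $M^o(E)$ is the image in $\dmo$ of the \v Cech complex $\dots\to E^{(2)}\to E^{(1)}$ of smooth varieties. Let $Chow^o$ denote the heart of the birational weight structure. The weight complex functor $\dmo\to K^b(Chow^o)$ acts termwise on such complexes; see \cite[\S5.2]{bs}. So the theorem has the following consequence.

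\begin{coro}\label{cwc}
In case 2 of Theorem \ref{tmain}, the complex
$$\dots\to M^o(E^{(3)})\to M^o(E^{(2)})\to M^o(E^{(1)})\to\z\to0$$
is contractible. In particular, the complexes obtained from it by applying $CH_0((-)_l)$ for any field $l\supset k$, or any unramified cohomology functor, are exact.
\end{coro}

\subsection{Applications to birational types}

Over an algebraically closed field of characteristic zero, an integral cubic hypersurface is either rational or a cone over a smooth cubic $X'$ of dimension at least $1$. (We regard $X'$ itself as such a cone.) The next lemma computes all the corresponding volumes.

\begin{lem}\label{lall}
Let $X/k(C)$ be a smooth projective variety that becomes birational to an integral cubic hypersurface over the algebraic closure of $k(C)$. Then after a suitable finite base change $\vol(X)$ is zero, or the class of a projective space, or $[Y\times\p^m]$ for a smooth cubic hypersurface $Y$.
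\end{lem}
\begin{proof}
After a base change, $X$ is rational or birational to $X'\times\p^m$ over $k(C)$. If $\dim X'\ge2$, apply Theorem \ref{tmain}. If $X'$ is a plane cubic, then after a further base change it has an snc model whose special fibre is either an elliptic curve or a cycle of $r\ge2$ rational curves. In the second case $\vol(X')=r[\p^1]-r[\p^1]=0$.
\end{proof}

\begin{coro}\label{cspec}
Let $\vv\to S$ be a smooth projective morphism with connected fibres to an integral $k$-variety. If the geometric generic fibre is birational (resp.\ stably birational) to an integral cubic hypersurface, then so is every closed fibre.
\end{coro}
\begin{proof}
Replacing $\vv$ by $\vv\times\p^a$ reduces the stable case to the other one, as a cone over a cubic is a cubic.

The birational map spreads out over a finite cover of a dense open subset of $S$. Pass to a smooth curve that maps through the given closed point and meets this open subset. So we may assume that $S=C$ and that the fibre in question is $V_0$.

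After any finite base change the volume of the generic fibre is $[V_0]\neq0$. By Lemma \ref{lall}, $V_0$ is rational or birational to $Y\times\p^m$. In the first case it is birational to a nodal cubic, and in the second to a cone over $Y$.
\end{proof}

\begin{coro}\label{cam}
Let $k=\com$ and let $\vv\to C$ be as in Proposition \ref{psplit}. If the Brauer group of $\widetilde{V_0}$ is non-zero, then the geometric generic fibre is not stably birational to any integral cubic hypersurface.

In particular, a very general quartic double solid is not stably birational to an integral cubic hypersurface of any dimension.
\end{coro}
\begin{proof}
The hypotheses of Proposition \ref{psplit} persist under base change, so the volume is always $[V_0]$. If the assertion failed, Lemma \ref{lall} would show that $V_0$ is stably rational or stably birational to a smooth cubic hypersurface $Y$. But $\operatorname{Br}(Y)=0$: this is clear for $\dim Y\le2$, and follows from the Lefschetz theorem otherwise. The Brauer group of a smooth projective variety is a stable birational invariant, so we have a contradiction.

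For the last assertion take the family $w^2=F_0+tF_1$. Here $w^2=F_0$ is an Artin--Mumford double solid \cite{am}, and the coefficients of the quartic $F_1$ are algebraically independent over the field generated by those of $F_0$. The special fibre has only ordinary double points, which are split because $k$ is algebraically closed. Its resolution has non-zero Brauer group. Finally, a suitable isomorphism $\overline{\com(t)}\cong\com$ identifies the geometric generic fibre with any prescribed double solid whose coefficients are algebraically independent over $\q$.
\end{proof}

\section{On cubics over henselian fields}\label{shens}

In this section $K$ is an algebraically closed valued field with valuation ring $\oo$ and residue field $k$, of arbitrary characteristics. We fix a cubic form $F$ over $\oo$ in $n+2\ge4$ variables. We assume that $X=\{F=0\}$ is smooth over $K$, and that the reduction $Y=\{f=0\}$ is {\it semistable and singular}. The symbols $q$ and $T$ refer to $f$.

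We also fix a henselian valued extension $L$ of $K$, with valuation ring $\oo_L$ and residue field $l$. Points of $X(L)$ are represented by primitive vectors over $\oo_L$.

\subsection{Parametrized points}

For distinct $P,Q\in X(L)$ we have
$$F(sP+tQ)=st\,\bigl(s\,d_PF(Q)+t\,d_QF(P)\bigr).$$
So the line $PQ$ lies in $X$ if and only if $d_PF(Q)=d_QF(P)=0$. Otherwise its third point of intersection with $X$ is
$$P*Q=d_QF(P)\,P-d_PF(Q)\,Q.$$

\begin{defi}
A point $P\in X(L)$ is {\it parametrized} if $P=\Phi(a)$, where $\Phi:U\to X$ is a $K$-morphism from an open subset $U$ of an affine space, and $a\in U(L)$.
\end{defi}

Points of $X(K)$ are parametrized. Every parametrized point is $R$-equivalent to a point of $X(K)$, as one sees by joining $a$ to a $K$-point of $U$ by a line.

\begin{lem}\label{lpar}
Let $Q\in X(L)$ be parametrized.

1. If $Q_0\in X(K)$ is distinct from $Q$ and the line $QQ_0$ does not lie in $X$, then $Q*Q_0$ is parametrized.

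2. Let $P\in X(L)$ satisfy $d_QF(P)=0$. Then $P$ is $R$-equivalent to a point of $X(K)$. If moreover $d_PF(Q)\neq0$, then $P$ is parametrized.
\end{lem}
\begin{proof}
1. Compose $\Phi$ with the rational map $x\mapsto x*Q_0$, which is defined at $Q$.

2. If $d_PF(Q)=0$, then $P=Q$ or the line $PQ$ lies in $X$, and the assertion is clear. Assume that $d_PF(Q)\ne0$.

Write $Q=\Phi(a)$. Shrinking $U$ around $a$, we may assume that $\Phi$ is given by a nowhere vanishing vector $\phi$. Since $X$ is smooth, we may also assume that $\ker d_\phi F$ is a trivial vector bundle on $U$. Its total space is then open in an affine space over $K$. For $D$ in this bundle,
$$F(s\phi+tD)=t^2\bigl(s\,d_DF(\phi)+t\,F(D)\bigr).$$
So $D\mapsto F(D)\,\phi-d_DF(\phi)\,D$ is a rational map to $X$ defined over $K$. At the $L$-point $(a,P)$ its value is a non-zero multiple of $P$.
\end{proof}

We will use a standard lifting statement.

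\begin{lem}\label{llift}
Let $G_1,\dots,G_r\in\oo[x_1,\dots,x_N]$. Let $v\in k^N$ be a common zero of their reductions, at which the zero set has codimension $r$. Then the $G_i$ have a common zero in $\oo^N$ that reduces to $v$.
\end{lem}
\begin{proof}
Adding linear equations, we may assume that $r=N$. The zero scheme is then quasi-finite and flat over $\oo$ at $v$ \cite[11.3.8]{ega}. As $\oo$ is henselian, its local ring at $v$ is a finite flat $\oo$-algebra \cite[18.5.11]{ega}. This algebra has a homomorphism to $K$, and the image lies in $\oo$ by integrality.
\end{proof}

The next proposition shows how a singular $k$-point of $Y$ is used.

\begin{pr}\label{pnode}
Let $P\in X(L)$ have reduction $y$, and let $v\in Y(k)$ be a singular point with $T(y,v,-)\neq0$. Then there is a parametrized $Q\in X(L)$ with reduction $v$ such that $d_QF(P)=0$.
\end{pr}
\begin{proof}
Write $\langle-,-\rangle=T(v,-,-)$ for the bilinear form of $q_v$.

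By Proposition \ref{pkey}(2), $q_v$ contains a hyperbolic plane, so its isotropic vectors span $W$. Hence $\langle y,-\rangle$ is not identically zero on some component of the quadric $q_v=0$. The form $f$ does not vanish on this component, since $Y$ is an integral cubic. So there is $e\in W$ with
$$q_v(e)=0,\qquad\langle y,e\rangle\neq0,\qquad f(e)\neq0.$$
Choose $e'\in W$ with $q_v(e')=0$ and $\langle e,e'\rangle=1$.

Consider $M=\{q_e=q_{e'}=0\}\subset W$. It contains $v$, where the differentials of its equations are $\langle e,-\rangle$ and $\langle e',-\rangle$. So near $v$ it is smooth of dimension $n$, and its tangent spaces are complementary to the span of $e$ and $e'$. If $f$ vanished on $M$ near $v$, then $d_xf$ would vanish at all nearby $x\in M$. This would give $\dim\Sigma\geq n-1$, contrary to Proposition \ref{pkey}(3). Hence $f=q_e=q_{e'}=0$ has codimension $3$ at $v$.

Lift $e,e'$ to vectors $D,D'$ over $\oo$. By Lemma \ref{llift} there is a vector $Q_0$ over $\oo$ reducing to $v$ with
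$$F(Q_0)=d_{Q_0}F(D)=d_{Q_0}F(D')=0.$$
Then
$$F(Q_0+aD+bD')=H(a,b)+F(aD+bD'),$$
where $H$ is a binary quadratic form with reduction $ab$. By Hensel's lemma we can change the basis $D,D'$ of their span, keeping the reductions, so that $H=ab$.

The plane section of $X$ spanned by $Q_0,D,D'$ has a node at $Q_0$. It is parametrized by
$$\gamma(s)=F(D+sD')\,Q_0-s\,(D+sD'),$$
and indeed $F(\gamma(s))=0$. The reduction $\bar\gamma$ satisfies $\bar\gamma(0)=f(e)v$ and $\bar\gamma'(0)=cv-e$ for some $c\in k$.

Now put $\varphi(s)=d_{\gamma(s)}F(P)\in\oo_L[s]$. Its reduction is $\bar\varphi(s)=q_y(\bar\gamma(s))$. Since $v$ is singular, we have $q_y(v)=0$ and $T(y,v,v)=0$. Therefore
$$\bar\varphi(0)=0,\qquad\bar\varphi'(0)=T\bigl(y,f(e)v,cv-e\bigr)=-f(e)\langle y,e\rangle\neq0.$$
As $L$ is henselian, $\varphi$ has a root $s_0$ in the maximal ideal of $\oo_L$. Take $Q=\gamma(s_0)$.
\end{proof}

\subsection{Triviality of \texorpdfstring{$R$}{R}-equivalence}

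By Proposition \ref{pss}, Theorem \ref{thens} follows from the next statement.

\begin{theo}\label{tr}
Under the assumptions of this section, all points of $X(L)$ are $R$-equivalent, and $A_0(X_L)=0$.
\end{theo}
\begin{proof}
The variety $X$ is Fano, hence rationally chain connected \cite[V.2.13]{kbook}. So all points of $X(K)$ are $R$-equivalent. Let $P\in X(L)$ have reduction $y$. We show that $P$ is $R$-equivalent to a point of $X(K)$.

{\it Step 1.} Fix a singular point $v_0\in Y(k)$. Let $Y^\circ\subset Y$ be the open set of those $x$ with $q_{v_0}(x)\ne0$ and $T(x,v_0,-)\neq0$. It is non-empty by Proposition \ref{pkey}(2,3).

Suppose that $y\in Y^\circ(l)$. Take $Q$ from Proposition \ref{pnode} with $v=v_0$. The reduction of $d_PF(Q)$ is a non-zero multiple of $d_yf(v_0)=q_{v_0}(y)\ne0$. So $P$ is parametrized, by Lemma \ref{lpar}(2).

{\it Step 2.} Suppose that $y$ is a smooth point of $Y$. We show again that $P$ is parametrized.

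The rational map $w\mapsto y*w$ of $Y_l$ to itself is defined wherever $d_yf(w)\neq0$. It commutes with the projection from $y$, which is generically finite on $Y_l$. Hence it is dominant. Since $Y(k)$ is dense in $Y_l$, there is a smooth point $w\in Y(k)$ with $d_yf(w)\neq0$ and $y*w\in Y^\circ(l)$. Lift $w$ to $Q_0\in X(K)$. Then $d_PF(Q_0)\neq0$, so the line $PQ_0$ does not lie in $X$.

If $d_{Q_0}F(P)=0$, apply Lemma \ref{lpar}(2) with $Q=Q_0$. Otherwise $P'=P*Q_0$ is distinct from $Q_0$ and reduces to $y*w$. So $P'$ is parametrized by Step 1, and $P=P'*Q_0$ is parametrized by Lemma \ref{lpar}(1).

{\it Step 3.} Suppose that $y$ is singular. By Lemma \ref{lpar}(2) it suffices to find a parametrized $Q$ with $d_QF(P)=0$. Let $v$ be the point given by Proposition \ref{pkey}(1).

In case (a), such a $Q$ is provided by Proposition \ref{pnode}.

In case (b), consider the equations $F(x)=0$ and $d_xF(P)=0$. Their reductions $f$ and $q_y$ vanish at $v$ and have independent differentials there. By Hensel's lemma they have a solution $Q$ over $\oo_L$ that reduces to $v$. The point $v$ is smooth on $Y$, so $Q$ is parametrized by Step 2.

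This proves the first assertion. Every finite extension $L'$ of $L$ is again henselian. A closed point of $X_L$ with residue field $L'$ comes from a point of $X(L')$, which is $R$-equivalent to a fixed $P_0\in X(K)$. So the closed point is rationally equivalent to $[L':L]\,P_0$. Hence $A_0(X_L)=0$.
\end{proof}

\subsection{The comparison with the specialization method}

\begin{coro}\label{cdiag}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$, and let $K$ be the algebraic closure of its fraction field. Let $\vv$ be a proper flat $R$-scheme. Assume that $\vv_K$ is integral and birational to a smooth cubic hypersurface $X$ as in Theorem \ref{thens}.

Then for every field $l\supset k$ and all smooth points $u\in V_0(l)$ and $u_0\in V_0(k)$ of the special fibre, we have $u=u_0$ in $CH_0(V_{0,l})$.
\end{coro}
\begin{proof}
Choose a complete discrete valuation ring $A\supset R$ with the same uniformizer and with residue field $l$. Lift $u$ and $u_0$ to $P\in\vv(A)$ and $P_0\in\vv(R)$. The possible lifts are Zariski dense in the generic fibre. So we may assume that $P$ and $P_0$ lie in the open set where $\vv_K$ is isomorphic to an open subset of $X$.

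Let $R'$ be the integral closure of $R$ in a finite extension of $\fr R$. Such an extension is totally ramified, so $A'=A\otimes_RR'$ is a complete discrete valuation ring with residue field $l$. The union $L$ of the fields $\fr A'$ is a henselian valued extension of $K$.

By Theorem \ref{thens}, $P=P_0$ in $CH_0(X_L)$. Since $X$ is smooth and projective, the closure of the graph of the birational map induces a homomorphism $CH_0(X_L)\to CH_0(\vv_L)$. So $P=P_0$ in $CH_0(\vv_L)$. This relation holds over one of the fields $\fr A'$. It remains to apply the specialization homomorphism of \cite[\S20.3]{ful} over $A'$.
\end{proof}

Take $l$ to be the function field of a generically reduced component of $V_0$, and $u$ its generic point. The corollary then says that the diagonal of this component decomposes in $V_0$. This is the relation that is contradicted in \cite{voi,ctp,tot,sch} in order to prove irrationality.

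\begin{coro}\label{clg}
Let $X$ be a complex cubic threefold whose coefficients are algebraically independent over $\q$. There are a valuation $\nu$ on $\com$ and a non-zero class in $A_0(X_{\com(X)})$ that vanishes over the henselization of $\com(X)$ at every extension of $\nu$.
\end{coro}
\begin{proof}
By \cite[Corollary 1.4]{efs}, $X$ has no decomposition of the diagonal. So the difference of its generic point and a complex point is non-zero in $A_0(X_{\com(X)})$.

Singular semistable cubic threefolds exist over $\overline\q$, because the GIT quotient is projective of positive dimension while its locus of smooth cubics is affine. Choose a place of $\com$ that sends the coefficients of $X$ to those of such a cubic, and apply Theorem \ref{tr}.
\end{proof}

\begin{rema}
1. There is no conflict between our results and \cite{efs}. That paper uses a degeneration with several independent parameters, and its obstruction concerns the intermediate Jacobian. The latter belongs to the first Tate twist, which vanishes in $\dmo$. Theorem \ref{tmain} shows that the result of \cite{efs} cannot be obtained from the volume or the limit birational motive of a degeneration with bad reduction. Nor can it be carried to cubics of higher dimension in this way.

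2. The remaining case of Theorem \ref{tmain} is good reduction, where the problem for $X$ is only exchanged for the same problem for a smooth cubic $Y$ of the same dimension. For $n\geq4$ we do not know whether there is a smooth cubic $Y$ over an algebraically closed field with $M^o(Y)\not\cong\z$.
\end{rema}

\end{document}
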